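# Universality of the logarithmic corner term in the entanglement entropy of interacting Dirac fermions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of the half-filled Hubbard model on the honeycomb lattice at weak coupling. Its low-energy excitations are massless Dirac fermions, but the state is not quasi-free. For every integer Rényi index $n\ge2$ and every lattice polygon, we prove that the entanglement entropy consists of a perimeter term, a logarithmic term and a bounded remainder. The coefficient of the logarithm does not depend on the interaction. It is a sum over the vertices of the corner function of the free massless Dirac operator in the continuum. The proof combines a renormalisation group analysis of the replica partition function with a Hardy-type inequality for a lattice Dirac operator with a branch line.

## 1. Introduction

The entanglement entropy of a quasi-free fermionic state is the trace of a function of a truncated Fermi projection. Its growth is therefore a problem of Szegő type [12]. For a Fermi surface of codimension one, the leading term is given by the Widom–Sobolev formula [23, 22, 17]. For massless Dirac fermions the Fermi surface shrinks to points, and the entropy is of area order [3, 10]. The area coefficient depends on the ultraviolet regularisation, so attention turns to the subsequent terms.

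Bollmann [2] showed that the point singularity and the vertices of a cube together produce a term of order $\log L$. He bounded this term for entire test functions. For polynomials of degree at most three he determined its coefficient and found it to be independent of the regularisation.

Physicists expect a much stronger independence. For a polygon with angles $\theta_i$, scaled by $L$, the Rényi entropy of a critical two-dimensional ground state should satisfy
$$S_n=AL-\log L\sum_i a(\theta_i)+O(1),\tag{1.1}$$
where the function $a$ depends only on $n$ and on the scaling limit [11, 7, 4]. For the free Dirac field it was computed in [8, 16]. The main use of (1.1) is for interacting systems, where $a$ serves to identify the low-energy theory. A standard test case is the Hubbard model on the honeycomb lattice. Quantum Monte Carlo simulations [9] indicate that $a$ keeps its free value throughout the semimetallic phase of this model.

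Giuliani and Mastropietro [13] constructed the ground state of this model at weak coupling, and the universality of its conductivity was proved in [14]. These results concern correlations of a fixed number of fields. The entropy involves all fields in the region at once, and it is no longer determined by a Fermi projection. We are not aware of a proof of (1.1) for any interacting model which is not exactly solvable.

The purpose of this article is to prove (1.1) for the weakly interacting model and all integers $n\ge2$, with the free Dirac corner function. We show that the change of the entropy caused by the interaction is a sum of local contributions, whose range decays too fast to produce a logarithm.

The starting point is the replica formula [6]. It expresses the entropy through $n$ copies of the system which are glued cyclically along a cut, a surface in three-dimensional space-time. The gluing is not a small perturbation. Moreover, quadratic terms supported on a surface are marginal, so they could change the coefficient of the logarithm. Two facts exclude this. First, a gauge transformation moves the cut, so that only its boundary curve matters. Second, a Hardy-type inequality with exponent strictly larger than $1/2$ makes every term on this curve irrelevant. The role of such terms is known in physics [18, 5]. The separation of bulk and boundary parts of an effective interaction is familiar from [1], and our treatment of the bulk uses the symmetry analysis of [13].

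Section 2 introduces the model and states the results. Section 3 contains the replica formula and the one-particle estimates. Section 4 treats a single renormalisation step, and Section 5 iterates it to prove the locality theorem. In Section 6 we reduce the problem to the vertices and identify the coefficient.

## 2. Preliminaries and main results

### 2.1. The model

Let $e_1=(1,0)$ and $e_{2,3}=(-\frac12,\pm\frac{\sqrt3}2)$, and let $\mathbb L$ be the lattice generated by their differences. The honeycomb lattice $\mathbb H$ is an arbitrary fixed translate of $\mathbb L\cup(\mathbb L+e_1)$. Let $\Gamma$ equal $1$ on the first sublattice and $-1$ on the second. Let $h$ be minus the adjacency operator, so that $\Gamma h=-h\Gamma$.

The symbol of $h$ is an off-diagonal $2\times2$ matrix with entries $\hat h(\pm\xi)$, where $\hat h(\xi)=-\sum_le^{i\xi\cdot e_l}$. Modulo the dual lattice, $\hat h$ vanishes only at the Dirac points $\pm\xi_F$, where $\xi_F=(0,4\pi/(3\sqrt3))$, and
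$$\hat h(\xi_F+\xi)=-\tfrac{3i}{2}(\xi_1+i\xi_2)+O(|\xi|^2).\tag{2.1}$$

Fix a compactly supported function $w:[0,\infty)\to\mathbb R$. On the torus $\mathbb T_N=\mathbb H/N\mathbb L$ we consider fermions with spin $\sigma\in\{\uparrow,\downarrow\}$ and Hamiltonian
$$H_U=\sum_{x,y,\sigma}h(x,y)c^*_{x\sigma}c_{y\sigma}+U\!\!\sum_{(x,\sigma)\ne(y,\sigma')}\!\!w(|x-y|)\big(c^*_{x\sigma}c_{x\sigma}-\tfrac12\big)\big(c^*_{y\sigma'}c_{y\sigma'}-\tfrac12\big).$$
The choice $w=\frac12 1_{\{0\}}$ gives the Hubbard model.

By a *ground state* we mean any limit, on local observables, of Gibbs states along a sequence with inverse temperature $\beta\to\infty$ and $N\ge\beta$. The state constructed in [13] is of this form. For finite $\Lambda\subset\mathbb H$, let $\rho_\Lambda$ be its reduced density matrix and put
$$S_n^U(\Lambda):=\frac1{1-n}\log\operatorname{tr}\rho_\Lambda^n .$$
For $U=0$ the ground state is quasi-free with Fermi projection $P=1_{(-\infty,0)}(h)$, and
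$$S_n^0(\Lambda)=2\operatorname{tr}\eta_n(1_\Lambda P1_\Lambda),\qquad \eta_n(t):=\frac{\log(t^n+(1-t)^n)}{1-n}.$$

The corner function is defined in the continuum. Let $P_D$ be the projection on $L^2(\mathbb R^2;\mathbb C^2)$ with symbol $\frac12(1-(\sigma_1\xi_1+\sigma_2\xi_2)/|\xi|)$, where $\sigma_1,\sigma_2$ are Pauli matrices. If $W$ is a wedge or a half-plane, then $\eta_n(1_WP_D1_W)$ is locally trace class away from $\partial W$. We write $\varrho_n(W,y)$ for the density of its trace.

Let $W$ be a wedge with apex $0$, angle $\theta$ and edge directions $t_1,t_2$. Let $H_l$ be the half-plane which coincides with $W$ near $t_l$. We set
$$a_n(\theta):=-\frac1{\log2}\int_{1<|y|<2}\Big[\varrho_n(W,y)-\sum_{l=1}^21_{\{y\cdot t_l>0\}}\,\varrho_n(H_l,y)\Big]dy.\tag{2.2}$$
The existence of the densities and the absolute convergence of (2.2) are proved in Section 6.

### 2.2. Main results

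**Theorem 2.1.** *Let $n\ge2$ be an integer. Let $\mathsf P$ be a closed simple polygon with $m$ vertices, all in $\mathbb L$, and interior angles $\theta_1,\dots,\theta_m$. Put $\Lambda_L:=L\mathsf P\cap\mathbb H$. There are $U_0,\delta>0$, depending only on $n$, $m$ and $w$, such that for $|U|\le U_0$ and every ground state*
$$S_n^U(\Lambda_L)=AL-4\log L\sum_{i=1}^ma_n(\theta_i)+O(1)\tag{2.3}$$
*and*
$$S_n^U(\Lambda_L)-S_n^0(\Lambda_L)=A'L+A''+O(L^{-\delta}),\tag{2.4}$$
*as $L\to\infty$ through the integers. The constants $A,A',A''$ do not depend on $L$.*

**Remark 2.2.**

(a) The factor $4$ counts two spins and two Dirac points. The logarithmic coefficient is independent of $U$, of $w$, and of the orientation and termination of the edges. In particular, the theorem covers both the zigzag and the bearded triangles simulated in [9].

(b) The number $-a_n(\pi/2)$ is the vertex coefficient of [2, Section 2.2] in dimension two, taken at the test function $\eta_n$.

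(c) We do not evaluate (2.2) or prove its positivity. The value found in the physics literature is $4a_2(\pi/3)\approx0.1324$ [16, 9].

(d) The replica formula requires an integer $n\ge2$. The von Neumann entropy is not covered.

Theorem 2.1 follows from a statement about general regions. Write $B_\rho(y)$ for the disc of radius $\rho$ about $y$. Let $\partial_r\Lambda$ be the set of sites within distance $r$ of both $\Lambda$ and $\Lambda^c$. We call $\Lambda$ *$K$-regular* if
$$|\partial_r\Lambda\cap B_\rho(y)|\le Kr\rho\qquad\text{for all $y$ and all }1\le r\le\rho .$$
The sites in a polygon with $m$ edges form a $Cm$-regular set.

**Theorem 2.3.** *Let $n\ge2$ be an integer and $K\ge1$. There are $U_0,\delta,C>0$ such that for $|U|\le U_0$ and every ground state there is a real function $s(\Lambda,x)$, defined for finite $K$-regular $\Lambda\subset\mathbb H$ and $x\in\mathbb H$, with the following properties.*

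1. *$S_n^U(\Lambda)-S_n^0(\Lambda)=\sum_xs(\Lambda,x)$, and the sum converges absolutely.*
2. *$s(\Lambda+y,x+y)=s(\Lambda,x)$ for $y\in\mathbb L$.*
3. *Put $s(\emptyset,\cdot)=s(\mathbb H,\cdot)=0$. If $\Lambda$ and $\Lambda'$ agree on $B_{2\rho}(y)$ and $\rho\ge1$, then*
$$\sum_{x\in B_\rho(y)}|s(\Lambda,x)-s(\Lambda',x)|\le C\rho^{-\delta}.\tag{2.5}$$

**Remark 2.4.** The free entropy has a density which satisfies (2.5) with $\delta=0$. Every dyadic scale can then contribute the same amount at a vertex, and this is the source of the logarithm. Theorem 2.3 says that the contributions of the interaction are summable over the scales.

## 3. The replica operator

In Sections 3–5, $\beta$ is large, $N\ge\beta$, and $\Lambda\subset\mathbb T_N$ is $K$-regular. The constants $C,c>0$ depend only on $n$, $K$ and $w$. We write $\|\cdot\|_q$ for the Schatten norms.

### 3.1. The replica formula

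Let $g$ be the unitary on $\mathbb C^n$ which maps each basis vector to the next one, and the last one to $(-1)^{n-1}$ times the first. Its eigenvalues are
$$e^{i\lambda_k},\qquad\lambda_k=2\pi k/n,\qquad k=-\tfrac{n-1}2,\dots,\tfrac{n-1}2 .$$
It is essential that $-1$ is not among them.

Put $g_\Lambda=g1_\Lambda+1_{\Lambda^c}$ and let $\mathcal U_\Lambda$ be its second quantisation for $n$ copies of the system. For a parameter $v\in[\frac12,2]$, to be chosen later, define
$$Z_\Lambda=\operatorname{Tr}\big(\mathcal U_\Lambda e^{-\beta H_U}\big),\qquad Z^v_\Lambda=\operatorname{Tr}\big(\mathcal U_\Lambda e^{-\beta vH_0}\big),$$
where the Hamiltonians are summed over the copies.

Space-time $\mathbb X=(\mathbb R/\beta\mathbb Z)\times\mathbb T_N$ has points $z=(t,x)$ and carries the maximum metric. On $\mathcal H=L^2(\mathbb X;\mathbb C^2\otimes\mathbb C^n)$ we consider the self-adjoint operator
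$$\mathcal D_\Lambda=i\Gamma(\partial_t+vh),\qquad f(0^+)=-g_\Lambda f(\beta^-).$$
It has compact resolvent, and it is invertible by Lemma 3.2 below.

Let $\psi,\bar\psi$ be Grassmann fields on $\mathbb X$, and write $\psi(f)=\int f\psi$. The Gaussian expectation with covariance $G$ is defined by
$$\langle\psi(f_1)\bar\psi(f_1')\cdots\psi(f_m)\bar\psi(f_m')\rangle_G=\det\Big(\int f_i\,Gf_j'\Big)_{i,j},$$
and vanishes on unbalanced monomials. If a kernel jumps at equal times, we use the mean of its one-sided limits.

Let $V_{\rm in}$ be obtained from $\int_0^\beta(H_U-vH_0)\,dt$ by replacing $c$ with $\psi$ and $c^*$ with $\bar\psi\,i\Gamma$, and dropping the constants $\frac12$.

**Lemma 3.1.** *In the Gibbs state, $\operatorname{tr}\rho_\Lambda^n=Z_\Lambda/Z_\emptyset$. Moreover, $Z_\Lambda/Z_\Lambda^v=\langle e^{-V_{\rm in}}\rangle_{\mathcal D_\Lambda^{-1}}$.*

*Proof.* Choose an eigenbasis of $\rho_\Lambda$ created from the vacuum by homogeneous polynomials $F_i(c^*)$. The products $F_{i_1}\cdots F_{i_n}$, with one factor in each copy, create an eigenbasis for $n$ copies. The operator $\mathcal U_\Lambda$ permutes the factors cyclically, up to signs. Its diagonal element vanishes unless all indices agree. If they agree and $F_i$ has degree $k$, the element equals $(-1)^{(n-1)k}(-1)^{(n-1)k^2}=1$. This proves the first identity. Applied to $vH_0$, it gives $Z^v_\Lambda>0$.

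Since $\mathcal U_\Lambda e^{-\beta vH_0}$ is a second-quantised operator, Wick's rule holds for the associated normalised functional. The time-ordered two-point function is a Green function of $\partial_t+vh$. Its boundary condition follows from the cyclicity of the trace and $c\,\mathcal U_\Lambda=\mathcal U_\Lambda g_\Lambda c$. Hence it equals $\mathcal D_\Lambda^{-1}i\Gamma$, and the second identity is the Dyson series. The equal-time convention accounts for the constants $\frac12$. ∎

### 3.2. A Hardy-type inequality

We call $F\subset\mathbb T_N$ *$r$-thin* if $|F\cap B_\rho(y)|\le Kr\rho$ for all $y$ and all $\rho\ge r$. This holds for $\partial_r\Lambda$. After enlarging $K$, it also holds for all sets of diameter at most $r$.

Let $1\le r\le\rho\le N$. The symbol of $h^2$ is smooth with non-degenerate zeros, so the kernel of $e^{-\rho^2h^2}$ is bounded by $C\rho^{-2}(1+|x-y|/\rho)^{-3}$. The projection $\Pi=1_{[0,2/\rho]}(|h|)$ is bounded above by $e^4e^{-\rho^2h^2}$. By Schur's test,
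$$\Pi(x,x)\le C\rho^{-2},\qquad\|1_F\Pi\|^2\le Cr/\rho\quad\text{for $r$-thin }F.\tag{3.1}$$

**Lemma 3.2.** *There is $\delta_0\in(0,\frac1{10})$ with the following property. Let $1\le R\le\beta$, $\mu=1/R$ and $E=(v^2h^2+\mu^2)^{1/2}$. Then every $f\in\operatorname{dom}\mathcal D_\Lambda$ satisfies*
$$\sup_t\|E^{\delta_0}f(t)\|\le C\mu^{\delta_0-1/2}\|(\mathcal D_\Lambda+i\mu)f\|.\tag{3.2}$$
*Moreover, $\|\mathcal D_\Lambda^{-1}\|\le C\beta$. If $I$ is an interval of length at most $r$, $1\le r\le R$, and $F$ is $r$-thin, then*
$$\|1_{I\times F}(R\mathcal D_\Lambda+i)^{-1}\|\le C(r/R)^{1/2+\delta_0}.\tag{3.3}$$

*Proof.* Put $h_\mu=vh+\mu\Gamma$, so that $|h_\mu|=E$. For $\rho=2,4,\dots$ let $\Pi_\rho$ be the spectral projection of $E$ onto $(\frac1{2\rho},\frac1\rho]$. Let $\Pi_1$ be the projection onto $(\frac12,\infty)$. Only $\rho\le R$ occur.

For dyadic $r<\rho$, put $\sigma=\sqrt{r\rho}$ and $\vartheta=(1-\operatorname{dist}(\cdot,\Lambda)/\sigma)_+$. The function $\vartheta-1_\Lambda$ is supported in $\partial_\sigma\Lambda$, so (3.1) gives $\|(\vartheta-1_\Lambda)\Pi_\rho\|\le C(r/\rho)^{1/4}$. Also,
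$$\|\Pi_r\vartheta\Pi_\rho\|\le2r\|h_\mu\vartheta\Pi_\rho\|\le Cr/\sigma .$$
Thus $\|\Pi_r1_\Lambda\Pi_\rho\|\le C(r/\rho)^{1/4}$, and Schur's test yields
$$\|E^\zeta1_\Lambda E^{-\zeta}\|\le C\qquad\text{for }|\operatorname{Re}\zeta|\le\tfrac18.\tag{3.4}$$

Let $\pi_\mu=(1+e^{\beta h_\mu})^{-1}$ and $\mathcal M=1+(g-1)1_\Lambda\pi_\mu$. On an eigenspace of $g$, this operator is block triangular with respect to $\Lambda\cup\Lambda^c$. Its diagonal blocks are normal, with spectrum on the chord from $1$ to $e^{i\lambda_k}$. Hence $\|\mathcal M^{-1}\|\le C$. By (3.4) and Cauchy's estimate, $\|E^\zeta\mathcal ME^{-\zeta}-\mathcal M\|\le C|\zeta|$ for small $\zeta$. We can therefore choose $\delta_0$ such that
$$\|E^{\delta_0}\mathcal M^{-1}E^{-\delta_0}\|\le C .$$
This perturbation argument goes back to Shneiberg [21].

Put $\Phi=(\partial_t+h_\mu)f$, so that $\|\Phi\|=\|(\mathcal D_\Lambda+i\mu)f\|$. Let $\Phi_\pm$ be its components for $h_\mu\ge0$ and $h_\mu<0$, and define
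$$f_1(t)=\int_0^te^{-(t-s)E}\Phi_+(s)\,ds-\int_t^\beta e^{-(s-t)E}\Phi_-(s)\,ds .$$
Then $\|E^{1/2}f_1(t)\|\le\|\Phi\|$. The boundary condition gives
$$f(t)=f_1(t)-e^{-th_\mu}(1-\pi_\mu)\,\mathcal M^{-1}\big(f_1(0)+g_\Lambda f_1(\beta)\big).$$
The operator $e^{-th_\mu}(1-\pi_\mu)$ is a contraction which commutes with $E$. Since $E\ge\mu$, this proves (3.2). The same formula with $\mu=0$ gives $\sup_t\|f(t)\|\le C\beta^{1/2}\|\mathcal D_\Lambda f\|$, and hence the bound on the inverse.

Finally, (3.1) implies
$$\|1_FE^{-\delta_0}\|\le C\sum_\rho\rho^{\delta_0}\min\{1,(r/\rho)^{1/2}\}\le Cr^{\delta_0}.$$
Integrating (3.2) over $I$ proves (3.3). ∎

### 3.3. Locality and Schatten norm estimates

Let $u(t)=g$ for $0<t<\beta/2$ and $u(t)=1$ for $\beta/2<t<\beta$. Put
$$\mathcal D^{(0)}=\mathcal D_\emptyset,\qquad\mathcal D^{(1)}=u\mathcal D_\emptyset u^*.$$
We call these operators and all $\mathcal D_\Lambda$ *admissible*. They differ only in their transmission conditions. Two of them *agree off* $S\subset\mathbb X$ if these conditions coincide outside $S$.

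Thus $\mathcal D_\Lambda$ and $\mathcal D_{\Lambda'}$ agree off $\{0\}\times(\Lambda\triangle\Lambda')$. For $a=0,1$, the operators $\mathcal D_\Lambda$ and $\mathcal D^{(a)}$ agree off $S_a$, where
$$S_0=\{0\}\times\Lambda,\qquad S_1=(\{0\}\times\Lambda^c)\cup(\{\beta/2\}\times\mathbb T_N).$$
For $\Lambda\neq\emptyset$ we define
$$\varphi_a=\tfrac12\operatorname{dist}(\cdot,S_a),\qquad d=\max\{\varphi_0,\varphi_1\}.$$
The function $d$ is small only near the boundary curve of the cut:
$$\{d\le\rho\}\subset[-2\rho,2\rho]\times\partial_{2\rho}\Lambda\qquad\text{if }8\rho<\beta.\tag{3.5}$$

For $1\le R\le\beta$ we partition $\mathbb X$ into *$R$-blocks* $Q=I\times F$, with $I$ a subinterval of $(0,\beta)$ and $\operatorname{diam}Q\le R$. We do this in such a way that a ball of radius $\rho\ge R$ meets at most $C(\rho/R)^3$ blocks.

An operator $X$ depending on the admissible operator $\mathcal D$ is *$R$-local* if
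$$\|1_QX1_{Q'}\|\le Ce^{-c\operatorname{dist}(Q,Q')/R},\qquad\|1_Q(X-X')1_{Q'}\|\le Ce^{-c(\operatorname{dist}(Q,Q')+\operatorname{dist}(Q,S))/R}$$
for all $R$-blocks. Here $X'$ belongs to any admissible operator which agrees with $\mathcal D$ off $S$. Sums, products and adjoints of $R$-local operators are $R$-local. So are power series in a small multiple of one of them. To see this, telescope the differences and use the submultiplicative norm $\sup_Q\sum_{Q'}e^{c\operatorname{diam}(Q\cup Q')/R}\|1_QX1_{Q'}\|$.

Fix an integer $p\ge16/\delta_0+1$ and put $\chi(s)=(1+s^2)^{-p}$.

**Lemma 3.3.** *Let $\mathcal D$ be admissible, let $1\le r\le R\le\beta$, and let $Q,Q'$ be $R$-blocks.*

*(a) The operator $(R\mathcal D+i)^{-1}$ is $R$-local, and $(\beta\mathcal D)^{-1}$ is $\beta$-local.*

*(b) We have $\|1_Q\chi(R\mathcal D)1_{Q'}\|_1\le Ce^{-c\operatorname{dist}(Q,Q')/R}$. If $Z\subset I\times F$ with $|I|\le r$ and $F$ $r$-thin, then*
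$$\|1_Z\chi(R\mathcal D)1_{Q'}\|_2\le C(r/R)^{(1+\delta_0)/2}e^{-c\operatorname{dist}(Z,Q')/R}.\tag{3.6}$$

*(c) The kernel of $\chi(R\mathcal D_\emptyset)$ is bounded by $CR^{-3}e^{-c|z-z'|/R}$.*

*Proof.* Write $\mathcal R=(R\mathcal D+i)^{-1}$.

(a) Conjugation with $e^{c\varphi/R}$, for a $1$-Lipschitz function $\varphi$, changes $R\mathcal D$ by an operator of norm $O(c)$. This gives the off-diagonal decay. With $\vartheta=\min\{1,\operatorname{dist}(\cdot,S)/R\}$ we have
$$\mathcal R-\mathcal R'=\mathcal R(1-\vartheta)-(1-\vartheta)\mathcal R'-\mathcal R[R\mathcal D,\vartheta]\mathcal R'.$$
Each term contains a bounded factor supported within distance $2R$ of $S$, which gives the second estimate. By Lemma 3.2, the same argument applies to $(\beta\mathcal D)^{-1}$.

(b) By unitary equivalence we may assume $\mathcal D=\mathcal D_\Lambda$. Let $Q=I\times F$, $\lambda\ge1$ and $\Pi=1_{[0,\lambda/R]}(E)$. Inequality (3.2) gives $\|1_Q(1-\Pi)\mathcal R\|\le C\lambda^{-\delta_0}$.

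The differential equation gives $\|R\partial_t\Pi\mathcal R\|\le2\lambda$. The embedding $H^1(I)\to L^2(I)$, with derivative $R\partial_t$, has bounded Hilbert–Schmidt norm, and $\|1_F\Pi\|_2\le C\lambda$ by (3.1). Hence $\|1_Q\Pi\mathcal R\|_2\le C\lambda^2$.

Taking $\lambda=k^{1/8}$ shows that the $k$th singular value of $1_Q\mathcal R$ is at most $Ck^{-\delta_0/8}$. Thus $\|1_Q\mathcal R\|_q\le C$ for $q=16/\delta_0$. Interpolation with (a) shows that $\|1_Q\mathcal R1_{Q'}\|_{2q}$ decays exponentially. By Hölder's inequality, the blocks of $\chi(R\mathcal D)=(\mathcal R\mathcal R^*)^p$ decay exponentially in trace norm. This remains true if the first factor $\mathcal R$ is omitted.

By (3.3), the left-hand side of (3.6) is therefore at most $C(r/R)^{1/2+\delta_0}$. It is also at most $Ce^{-c\operatorname{dist}(Z,Q')/R}$. A weighted geometric mean gives (3.6).

(c) We have $\mathcal D_\emptyset^2=-\partial_t^2+v^2h^2$. For $k=(k_0,\xi)$, let $|k|_F$ be the distance to the points $(0,\pm\xi_F)$, modulo the dual lattice. The symbol of $\chi(R\mathcal D_\emptyset)$ is analytic for $|\operatorname{Im}k|\le c/R$, and is bounded there by $C(1+R|k|_F)^{-2p}$. Shift the contour in the Fourier integral and sum over the periodic images. ∎

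## 4. Estimates for a single scale

### 4.1. Interactions and their norms

An *interaction* is an even series $V=\sum_{m\ge2}V_m$ in the fields, with antisymmetric kernels. For a tuple of blocks $\mathbf Q=(Q_1,\dots,Q_m)$ we define a size $|V|(\mathbf Q)$ in one of two ways.

- In the first step of the iteration, the *legs* in $Q$ are the components of $\psi(z)$ and $\bar\psi(z)$ with $z\in Q$. The kernels are measures, and $|V|(\mathbf Q)$ is the total variation on $Q_1\times\dots\times Q_m$.
- In all later steps, the legs in $Q$ are $\psi(f)$ and $\bar\psi(f)$ with unit vectors $f\in\mathcal H$ supported in $Q$. Then $|V|(\mathbf Q)$ is the projective tensor norm of the restriction of $V_m$ to $\mathbf Q$.

In both cases this restriction is a superposition of products of legs, with total weight arbitrarily close to $|V|(\mathbf Q)$. For quadratic terms the projective norm is the trace norm.

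Let $\varphi\ge0$ be $1$-Lipschitz on $\mathbb X$. With $Y=\bigcup_iQ_i$, put $\tau_\varphi(\mathbf Q)=\max\{\operatorname{diam}Y,\sup_Y\varphi\}$. This quantity increases with $Y$. If another tuple is attached along a common block, it increases by at most the diameter of that tuple. We define
$$\|V\|_{b,\ell,\varphi}=\sum_{m\ge2}b^m\sup_Q\sum_{\mathbf Q\ni Q}e^{\tau_\varphi(\mathbf Q)/\ell}|V|(\mathbf Q),\qquad\|G\|_{\ell,\varphi}=\sup_Q\sum_{Q'}e^{\tau_\varphi(Q,Q')/\ell}|G|(Q,Q').$$
Here $|G|(Q,Q')$ is the supremum of the modulus of the two-point function of legs in $Q$ and $Q'$. We omit $\varphi$ if it vanishes. Constant terms are ignored in the norms.

Following [19], a covariance has *determinant bound* $b$ if
$$\big|\det\big(\langle u_i,u_j'\rangle\langle\psi_i\bar\psi_j\rangle_G\big)_{i,j\le m}\big|\le b^{2m}$$
for all $m$, all legs $\psi_i,\bar\psi_j$ and all unit vectors $u_i,u'_j$. Determinant bounds add under sums of covariances. For legs of the second kind, $b=\|G\|^{1/2}$ is a determinant bound by Gram's inequality.

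### 4.2. Integration

Write $\mu_G*V$ for the Gaussian convolution. Define the constant $E_G(V)$ and the interaction $\mathcal F_G(V)$ by the cumulant expansion of
$$\mu_G*e^{-V}=e^{-E_G(V)-\mathcal F_G(V)}.\tag{4.1}$$
Put $\mathcal N_G(V)=\mathcal F_G(V)-\mu_G*V$, without its constant term.

For a bounded function $\vartheta$ on $\mathbb X$, let $V^\vartheta$ arise by multiplying each kernel $V_m$ with $\frac1m\sum_i\vartheta(z_i)$. We localise the constant by setting
$$E_G(V;\vartheta)=\int_0^1\frac{\langle V^\vartheta e^{-sV}\rangle_G}{\langle e^{-sV}\rangle_G}\,ds .$$
This is linear in $\vartheta$, does not depend on the blocks, and satisfies $E_G(V;1)=E_G(V)$.

We use the following form of the Brydges–Battle–Federbush bound; see [15, Appendix D] and [20, 19]. Let $G$ have determinant bound $b$. The joint cumulant, for $\mu_G*$, of $k$ even products of legs is a sum of monomials. They are indexed by $k-1$ disjoint pairs of legs which join the products into a tree, and by a subset of the other legs which is retained. The coefficient is bounded by the product of the moduli of the $k-1$ two-point functions, times a factor $b$ for each leg which is neither paired nor retained.

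**Lemma 4.1.** *Let $G,G'$ have determinant bound $b\ge1$, and let $\|G\|_\ell,\|G'\|_\ell\le\mathsf g$ with $\mathsf g\ge1$. Suppose that $\|V\|_{8b,\ell},\|V'\|_{8b,\ell}\le\mathsf v\le c/\mathsf g$. Then the expansion converges, (4.1) holds, and:*

*(a) $\|\mu_G*V\|_{b,\ell',\varphi}\le\|V\|_{2b,\ell',\varphi}$ for every $\ell'>0$.*

*(b) $\|\mathcal N_G(V)-\mathcal N_G(V')\|_{b,\ell,\varphi}\le C\mathsf g\mathsf v\|V-V'\|_{8b,\ell,\varphi}$.*

*(c) $\|\mathcal F_G(V)-\mathcal F_{G'}(V)\|_{b,\ell,\varphi}\le C\mathsf v\|G-G'\|_{\ell,\varphi}$.*

*(d) If $|\vartheta|\le1_Q$ for a block $Q$, then*
$$|E_G(V;\vartheta)-E_{G'}(V';\vartheta)|\le Ce^{-\sup_Q\varphi/\ell}\big(\|V-V'\|_{8b,\ell,\varphi}+\mathsf v\|G-G'\|_{\ell,\varphi}\big).$$

*Proof.* In (a), each leg is either retained or integrated, and $\tau_\varphi$ is monotone.

For $k\ge2$, we claim that the joint cumulant of $W_1,\dots,W_k$ has $\|\cdot\|_{b,\ell,\varphi}$-norm at most
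$$k(k-2)!\,\mathsf g^{k-1}\|W_1\|_{4b,\ell,\varphi}\prod_{i\ge2}\|W_i\|_{4b,\ell}.\tag{4.2}$$
The weight of a resulting monomial is at most the product of the weights of the vertices and lines, with $\varphi$ occurring only in $W_1$. Choose as root a vertex with a leg in the distinguished block, which gives the factor $k$. Then sum over the blocks from the leaves towards the root.

There are $(k-2)!/\prod(d_i-1)!$ trees with degrees $d_i$. A vertex with $m$ legs and degree $d_i$ contributes at most $\frac{m!}{(m-d_i)!}(2b)^{m-d_i}$. Since $b\ge1$,
$$\sum_{l\ge1}\frac{m!\,(2b)^{m-l}}{(m-l)!(l-1)!}\le mb(3b)^{m-1}\le(4b)^m .$$
This proves (4.2). Convergence and (b) follow by summing over $k$, with a telescoping sum for (b).

There are finitely many blocks, so the constant terms converge too. Both sides of (4.1), taken at $sV$, are then analytic for $|s|\le1$ in the Banach algebra with norm $\sum_mb^m\sum_{\mathbf Q}|V|(\mathbf Q)$. They have the same Taylor series, so they agree.

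For (c), the covariances $G_s=G+s(G'-G)$ have determinant bound $2b$. Hence $F=\mathcal F_{G_s}(V)$ satisfies $\|F\|_{2b,\ell}\le2\mathsf v$. Differentiating (4.1) gives Polchinski's equation: $\partial_sF$ consists of one contraction with $G'-G$, either within $F$ or between two copies of $F$. We assign $\varphi$ to this line. The choice of the contracted legs costs at most $m^2\le C2^m$ per vertex. This proves (c).

For (d), add two legs $\bar\sigma,\sigma$ with zero covariance, located in $Q$. Every tuple contributing to $V^\vartheta$ contains $Q$. Therefore $sV+(8b)^{-2}\bar\sigma\sigma V^\vartheta$ has at most twice the norm of $V$, and the same holds for differences. The coefficient of $\bar\sigma\sigma$ in its image under $\mathcal F_G$ is $(8b)^{-2}$ times the integrand of $E_G(V;\vartheta)$. Now apply (a)–(c). ∎

### 4.3. Rescaling

We choose constants in the following order. First $\kappa>0$ is fixed, small compared with all decay rates $c$. Then $M$ is taken large, and $b$ is a large constant times $M^{1/2}$. Constants which may depend on $M$ are written $C_M$. Put
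$$R_j=M^j,\qquad\ell_j=R_j/\kappa,\qquad R_J\le\beta<R_{J+1}.$$
We abbreviate $\|V\|_{[j],\varphi}=\|V\|_{8b,\ell_j,\varphi}$, taken with respect to $R_j$-blocks and legs of the second kind.

Let $\mathcal S_A$ be the substitution $\psi\mapsto A\psi$, $\bar\psi\mapsto\bar\psi A$. For $0\le j<J$ put $A_j=M^{1/2}\chi(R_{j+1}\mathcal D)$.

**Lemma 4.2.** *With the norms on the right-hand sides referring to $R_j$-blocks, we have:*

*(a) $\|\mathcal S_{A_j}V\|_{[j+1],\varphi}\le CM^3\|V\|_{b,\ell_{j+1},\varphi}$.*

*(b) If $\mathcal D=\mathcal D_\emptyset$ and $V_2=0$, then $\|\mathcal S_{A_j}V\|_{[j+1]}\le CM^{-1}\|V\|_{b,\ell_{j+1}}$.*

*(c) $\|\mathcal S_{A_j}V\|_{[j+1],d}\le CM^{-\delta_0}\|V\|_{b,\ell_j,d}$.*

*(d) If $\mathcal D,\mathcal D'$ agree off $S$ and $\varphi\le\operatorname{dist}(\cdot,S)$, then $\|\mathcal S_{A_j}V-\mathcal S_{A'_j}V\|_{[j+1],\varphi}\le C_M\|V\|_{b,\ell_{j+1}}$.*

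Part (c) is the central estimate. Every term near the boundary curve contracts, including the quadratic ones.

*Proof.* Write $r,R,\ell,\ell'$ for $R_j,R_{j+1},\ell_j,\ell_{j+1}$. Primed blocks are $R$-blocks, and the others are $r$-blocks. Define
$$\alpha(Q)=\sum_{Q'}e^{2\operatorname{diam}(Q\cup Q')/\ell'}\|1_QA_j1_{Q'}\|.$$
By (3.6), $\alpha(Q)\le CM^{-\delta_0/2}$. For $\mathcal D_\emptyset$, Lemma 3.3(c) gives $\alpha(Q)\le CM^{-1}$.

Substitute leg by leg and use that $A_j$ is self-adjoint. The contribution of $V_m$ to $\|\mathcal S_{A_j}V\|_{[j+1],\varphi}$ is then at most
$$(8b)^m\sup_{Q'}\sum_{\mathbf Q}e^{\tau_\varphi(\mathbf Q)/\ell'}|V|(\mathbf Q)\sum_{i=1}^me^{-\operatorname{dist}(Q_i,Q')/\ell'}\prod_{k=1}^m\alpha(Q_k).\tag{4.3}$$
Since $\sum_Qe^{-\operatorname{dist}(Q,Q')/\ell'}\le CM^3$, this proves (a) and (b).

For (d), telescope over the legs. The leg carrying $A_j-A_j'$ absorbs the weight $\varphi$ by Lemma 3.3(a), and the other legs are estimated as in (4.3).

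For (c), put $\tilde\alpha(Q)=\alpha(Q)e^{-\sup_Qd/(6\ell)}$. We claim that, for every $Q''$,
$$\sum_{Q:\,Q\cap Q''\ne\emptyset}\tilde\alpha(Q)^2\le CM^{-\delta_0}.\tag{4.4}$$
The Cauchy–Schwarz inequality gives
$$\alpha(Q)^2\le CM\sum_{Q'}e^{5\operatorname{diam}(Q\cup Q')/\ell'}\|1_Q\chi(R\mathcal D)1_{Q'}\|_2^2 .$$
Squared Hilbert–Schmidt norms add over disjoint blocks $Q$. By (3.5) and (3.6), the blocks which meet $Q''$ and satisfy $\sup_Qd\le kr$ therefore have
$$\sum\alpha(Q)^2\le CM(k/M)^{1+\delta_0},$$
provided that $8k<M$. For $8k\ge M$ the same bound follows from the trace norm estimate in Lemma 3.3(b). Summing over $k$ with the exponential weight proves (4.4).

Now take $\varphi=d$ in (4.3). The norm on the right-hand side of (c) leaves a spare factor $e^{-\tau_d(\mathbf Q)/(2\ell)}$. For each $i$ choose one $k\ne i$. The spare factor times $\alpha(Q_i)\alpha(Q_k)$ is at most
$$e^{-\operatorname{diam}(Q_i\cup Q_k)/(6\ell)}\tilde\alpha(Q_i)\tilde\alpha(Q_k).$$
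Multiply this by $e^{-\operatorname{dist}(Q_i,Q')/\ell'}$ and sum over both blocks. By $2xy\le x^2+y^2$ and (4.4), the result is at most $CM^{-\delta_0}$. The remaining factor $m8^m(\sup\alpha)^{m-2}$ is bounded for large $M$. ∎

### 4.4. Quadratic terms without the cut

In this subsection $\mathcal D=\mathcal D_\emptyset$. We call an operator $T=i\Gamma T^\circ$ *invariant* if:

- $T^\circ$ acts trivially on spin and replica indices and has a real kernel;
- this kernel, extended antiperiodically in time, is invariant under time translations and under all Euclidean symmetries of $\mathbb H$;
- $T^\circ(z,z')=-\Gamma(x)\Gamma(x')T^\circ(z',z)$.

The last condition is particle–hole symmetry. We use the norm
$$[T]_j=\sup_Q\sum_{Q'}e^{\operatorname{diam}(Q\cup Q')/\ell_j}\big(\|1_QT1_{Q'}\|_1+\|1_{Q'}T1_Q\|_1\big)$$
on $R_j$-blocks. It is comparable to $b^{-2}\|\bar\psi T\psi\|_{[j]}$.

Fix a torus momentum $k_*=(\pi/\beta,\xi_*)$ with $\beta^{-1}\le|\xi_*-\xi_F|\le C\beta^{-1}$. In terms of the $2\times2$ symbols, define
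$$\mathcal L_jT=R_j^{-1}\operatorname{Re}\Big(\frac{\hat T_{11}(k_*)}{\hat{\mathcal D}_{11}(k_*)},\frac{\hat T_{12}(k_*)}{\hat{\mathcal D}_{12}(k_*)}\Big)\in\mathbb R^2 .$$
The symbol of $\mathcal D^2$ is scalar. Hence
$$\mathcal L_{j+1}(A_jTA_j)=q_j\mathcal L_jT,\qquad(1+CR_{j+1}^2/\beta^2)^{-2p}\le q_j\le1,\tag{4.5}$$
and in particular $\prod_{j<J}q_j\ge c$.

**Lemma 4.3.** *If $T$ is invariant, then $|\mathcal L_jT|\le C[T]_j$. For $j<J$ we also have*
$$[A_jTA_j]_{j+1}\le C|\mathcal L_jT|+CM^{-1}[T]_j .$$

*Proof.* Let $[T]_j=1$, $r=R_j$ and $R=Mr$. The Cauchy–Schwarz inequality gives $\int_Q\int_{Q'}|T|\le Cr^3\|1_QT1_{Q'}\|_1$. Averaging over translations, we obtain $\int|T(z,z')|e^{|z-z'|/\ell_j}dz'\le C$.

Lift the kernel to $\mathbb R\times\mathbb H$ by restricting $z-z'$ to the Wigner–Seitz cell of the periods, with boundary points shared equally. This preserves the symmetries and the symbol at torus momenta. The lifted symbol is analytic for $|\operatorname{Im}k|\le1/(4\ell_j)$, and its derivatives of order $l\le2$ are $O(r^l)$ there.

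The entry $\hat T^\circ_{11}$ is imaginary and odd in $k$, by reality and particle–hole symmetry. The reflection $\xi_2\mapsto-\xi_2$ then makes $\hat T^\circ_{11}(k_0,\xi_F)$ odd in $k_0$. The rotation $O$ by $2\pi/3$ forces its $\xi$-gradient at $\xi_F$ to vanish.

For the off-diagonal entry, the rotation gives
$$\hat T^\circ_{12}(k_0,\xi_F+O\xi)=e^{2\pi i/3}\,\hat T^\circ_{12}(k_0,\xi_F+\xi).$$
This entry therefore vanishes at $\xi=0$, and its linear part is a multiple of $\xi_1+i\xi_2$. Reality and the reflection make the factor imaginary, as in (2.1). The other entries and the other Dirac point follow by inversion and reflection.

Altogether, $\hat T^\circ$ agrees up to $O(r^2|k|_F^2)$ with the symbol of $r(\zeta_1\partial_t+\zeta_2vh)$, where $\zeta\in\mathbb R^2$ and $|\zeta|\le C$. It follows that $\mathcal L_jT=\zeta+O(r/\beta)$, which proves the first claim.

For $j<J$ we have $r/\beta\le1/M$. In the strip $|\operatorname{Im}k|\le c/R$, the symbol of $MT\chi(R\mathcal D)$ is then bounded by
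$$C\big(|\mathcal L_jT|+M^{-1}\big)(1+R|k|_F)^{2-2p}.$$
As in Lemma 3.3(c), its kernel is bounded by $C(|\mathcal L_jT|+M^{-1})R^{-3}e^{-c|z-z'|/R}$. Multiply by the remaining factor $\chi(R\mathcal D)$ and use Lemma 3.3(b). ∎

## 5. Iteration and locality

Let $\epsilon>0$ be small, depending on $M$, and assume $|U|\le\epsilon^6$. We introduce parameters $\nu\in\mathbb R^2$ with $|\nu|\le\epsilon^4$ and set $v=1+\nu_1-\nu_2$. They will compensate the renormalisation of the field strength and of the velocity.

### 5.1. The flow

Put $\chi_0=\chi(\mathcal D)$ and $\gamma(s)=(1-\chi(s)^2)/s$. Define
$$\Theta=\nu_1\mathcal D\chi_0^2(1+\nu_1\chi_0^2)^{-1},\qquad V_{-1}=V_{\rm in}+\bar\psi\Theta\psi .$$
A change of Gaussian weight gives
$$\langle e^{-V_{\rm in}}\rangle_{\mathcal D^{-1}}=\det(1+\nu_1\chi_0^2)^{-1}\,\langle e^{-V_{-1}}\rangle_{\mathcal D^{-1}(1+\nu_1\chi_0^2)}.$$
We further define
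$$G_{-1}=\gamma(\mathcal D),\quad A_{-1}=(1+\nu_1)^{1/2}\chi_0,\quad G_j=M\gamma(R_{j+1}\mathcal D)\ \ (0\le j<J),\quad G_J=(R_J\mathcal D)^{-1}.$$
These operators satisfy
$$\mathcal D^{-1}(1+\nu_1\chi_0^2)=G_{-1}+A_{-1}\mathcal D^{-1}A_{-1},\qquad(R_j\mathcal D)^{-1}=G_j+A_j(R_{j+1}\mathcal D)^{-1}A_j .$$

The flow is given by
$$V_{j+1}=\mathcal T_jV_j:=\mathcal S_{A_j}\mathcal F_{G_j}(V_j).$$
We write $E_j(\vartheta)=E_{G_j}(V_j;\vartheta)$, and add $\operatorname{tr}[\vartheta\log(1+\nu_1\chi_0^2)]$ to this quantity for $j=-1$. As long as all $V_j$ are small, we have
$$Z_\Lambda/Z_\Lambda^v=\exp\Big(-\sum_{j=-1}^JE_j^\Lambda(1)\Big).\tag{5.1}$$
Indeed, the identity $\langle F\rangle_{G+AG'A}=\langle\mathcal S_A(\mu_G*F)\rangle_{G'}$ holds for monomials, and it extends to our series by continuity. The expectation with covariance $G'=(R_j\mathcal D)^{-1}$ is continuous for every $b$, because an $m\times m$ determinant is bounded by the product of the $m$ largest singular values of this compact operator.

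**Lemma 5.1.** *The kernels of $G_{-1}$, $\chi_0$, $\Theta/\nu_1$ and $\nu_1^{-1}\log(1+\nu_1\chi_0^2)$ are bounded by $Ce^{-c|z-z'|}$. For operators which agree off $S$, their differences are bounded by $Ce^{-c(|z-z'|+\operatorname{dist}(z,S))}$. The covariance $G_{-1}$ has determinant bound $C$ for legs of the first kind.*

*Proof.* Let $\mathcal R_0=(i\Gamma\partial_t+i)^{-1}$, with the transmission conditions of $\mathcal D$. It is diagonal in $x$. For $\mathcal D_\Lambda$ and $\Gamma(x)=1$, the kernel of $i\mathcal R_0$ is
$$e^{-|t-t'|}1_{\{t>t'\}}-g_\Lambda(1+g_\Lambda e^{-\beta})^{-1}e^{-t}e^{-(\beta-t')},\qquad t,t'\in(0,\beta).$$
For $\Gamma(x)=-1$ it is the adjoint kernel, and for $\mathcal D^{(1)}$ we conjugate with $u$. The difference of two such kernels is bounded and solves $(\pm\partial_t+1)f=0$ off $S$. Hence $\mathcal R_0$ satisfies both pointwise bounds.

The resolvent identity and Lemma 3.3(a) show that each of the operators $G_{-1}-\mathcal R_0$, $\chi_0$, $\Theta/\nu_1$ and $\nu_1^{-1}\log(1+\nu_1\chi_0^2)$ has the form $\mathcal R_0X\mathcal R_0$ with $X$ $1$-local. Their kernels are thus inner products of uniformly bounded vectors in $\mathcal H$, that is, Gram kernels. The pointwise bounds follow by the Cauchy–Schwarz inequality.

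The function $e^{-|t-t'|}$ and the second term of the displayed kernel are also Gram kernels. By [19, Theorem 1.3], a Gram kernel with vectors of norm at most $C$ keeps the determinant bound $C$ after multiplication by $1_{\{t>t'\}}$ or $1_{\{t\ge t'\}}$. The same holds for the reversed order. This proves the last claim. ∎

We apply Lemma 4.1 to the first step, with $1$-blocks, length $\ell_0$, and a large constant times $b$ in place of $b$. By Lemma 5.1, the substitution $\mathcal S_{A_{-1}}$ turns a leg of the first kind into an exponentially decaying sum of legs of the second kind. It is estimated as in (4.3). We obtain
$$\big\|V_0-\bar\psi A_{-1}\big[(1-v)i\Gamma h+\Theta\big]A_{-1}\psi\big\|_{[0]}\le C_M\epsilon^6,\qquad\|V_0\|_{[0]}+\|V_0-V_0'\|_{[0],\varphi}\le C_M\epsilon^4 .\tag{5.2}$$
Here and below, primes refer to an operator which agrees with $\mathcal D$ off $S$, and $\varphi\le\operatorname{dist}(\cdot,S)$.

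For $0\le j\le J$, Lemmas 3.2 and 3.3 show that $G_j$ has determinant bound $b$, and that $\|G_j\|_{\ell_{j+1}}$ and $\|G_j-G_j'\|_{\ell_{j+1},\varphi}$ are at most $C_M$. For $0\le j<J$ and $\|V\|_{[j]},\|V'\|_{[j]}\le\epsilon$, Lemmas 4.1 and 4.2 therefore give
$$\|\mathcal T_jV-\mathcal T_j'V'\|_{[j+1],\varphi}\le C_M\big(\|V-V'\|_{[j],\varphi}+\|V'\|_{[j]}\big),\tag{5.3}$$
$$\|\mathcal T_jV-\mathcal T_jV'\|_{[j+1],d}\le(CM^{-\delta_0}+C_M\epsilon)\|V-V'\|_{[j],d}.\tag{5.4}$$
For (5.4), treat $\mu_{G_j}*(V-V')$ by Lemmas 4.1(a) and 4.2(c). Treat the nonlinear part by Lemmas 4.1(b) and 4.2(a).

### 5.2. The flow without the cut

**Lemma 5.2.** *There is a choice of $\nu$, depending on $\beta$, $N$ and $U$, such that the flow for $\mathcal D_\emptyset$ satisfies $\|V^\emptyset_j\|_{[j]}\le C_M\epsilon^3R_j^{-1/2}$ for $0\le j\le J$.*

*Proof.* Write $V_j=\bar\psi T_j\psi+W_j$, where $W_j$ has degree at least four. In the variables $\psi$ and $\bar\psi\,i\Gamma$, all covariances and interactions are real. They are invariant under time translations, lattice symmetries and the particle–hole transformation. They also conserve the charge of each spin component in each copy, and are symmetric under spin flips and permutations of the copies. The substitutions preserve these properties. Hence $T_j$ is invariant.

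By Lemmas 4.1 and 4.2, we have $T_{j+1}=A_jT_jA_j+N_j$ with
$$[N_j]_{j+1}\le C_M\big(\|W_j\|_{[j]}+\|V_j\|_{[j]}^2\big),\qquad\|W_{j+1}\|_{[j+1]}\le CM^{-1}\|W_j\|_{[j]}+C_M\|V_j\|^2_{[j]}.$$

We first modify the flow. After each step, multiply $T_{j+1}$ by the largest number in $(0,1]$ for which $[T_{j+1}]_{j+1}\le\epsilon^3R_{j+1}^{-1/2}$. The modified flow exists for all $|\nu|\le\epsilon^4$. Starting from (5.2), induction gives
$$\|W_j\|_{[j]}\le\epsilon^5R_j^{-1/2},\qquad[N_j]_{j+1}\le C_M\epsilon^5R_j^{-1/2}.$$

Consider
$$\Phi(\nu)=\mathcal L_0T_0+\sum_{j=0}^{J-1}(q_0\cdots q_j)^{-1}\mathcal L_{j+1}N_j .$$
This function is continuous. Indeed, there are finitely many blocks and scales, the covariances and substitutions depend continuously on $\nu$, and all series converge uniformly.

The explicit term in (5.2) contributes $\nu+O(|\nu|^2+|\nu|\beta^{-2})$ to $\mathcal L_0T_0$. Thus
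$$|\Phi(\nu)-\nu|\le C_M\epsilon^5+C\epsilon^4\beta^{-2}\le\epsilon^4 .$$
By Brouwer's theorem, $\Phi$ has a zero in the disc $|\nu|\le\epsilon^4$.

For this $\nu$, suppose that $T_1,\dots,T_j$ have not been modified. Then (4.5) and $\Phi(\nu)=0$ give
$$\mathcal L_jT_j=-\sum_{i=j}^{J-1}(q_j\cdots q_i)^{-1}\mathcal L_{i+1}N_i=O\big(C_M\epsilon^5R_j^{-1/2}\big).$$
By Lemma 4.3, before modification,
$$[T_{j+1}]_{j+1}\le(C_M\epsilon^2+CM^{-1})\epsilon^3R_j^{-1/2}\le\epsilon^3R_{j+1}^{-1/2}.$$
So the modification is never active. ∎

### 5.3. The flow with the cut

We keep this value of $\nu$ for all $\Lambda$. Let $V_j^{(a)}$ be the flow for $\mathcal D^{(a)}$.

The interaction $V_{\rm in}$ is local in time and invariant under $g$, and all other objects are functions of $\mathcal D$. Hence $V_j^{(1)}$ is the gauge transform of $V_j^{(0)}=V_j^\emptyset$ by $u$. The two have the same norms and the same values $E_j(\vartheta)$. Since $V^\emptyset_j$ is invariant under $g$, they coincide on every tuple of blocks on whose union $u$ is constant.

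**Lemma 5.3.** *For $\Lambda\neq\emptyset$ and $0\le j\le J$,*
$$\Delta_j:=\sum_{a=0}^1\|V_j^\Lambda-V_j^{(a)}\|_{[j],\varphi_a}\le\epsilon^2R_j^{-\delta_0/2}.$$

*Proof.* The case $j=0$ follows from (5.2). Assume the bound for some $j<J$.

Define $\tilde V$ to equal $V_j^{(a)}$ on the tuple $\mathbf Q$, where $a$ maximises $\tau_{\varphi_a}(\mathbf Q)$, with $a=0$ in case of a tie. Since $\tau_d=\max_a\tau_{\varphi_a}$, we have
$$\|V_j^\Lambda-\tilde V\|_{[j],d}\le\Delta_j .$$

The difference $\tilde V-V_j^{(a)}$ lives on tuples for which $a$ minimises $\tau_{\varphi_a}$ and $u$ is not constant on the union $Y$. Such a set $Y$ contains a point within distance $\operatorname{diam}Y$ of $\{0,\beta/2\}\times\mathbb T_N=S_0\cup S_1$. All of $Y$ is then within distance $2\operatorname{diam}Y$ of one of the sets $S_0,S_1$. Therefore $\tau_{\varphi_a}(\mathbf Q)=\operatorname{diam}Y$, and
$$\|\tilde V-V_j^{(a)}\|_{[j],\varphi_a}\le2\|V_j^\emptyset\|_{[j]}.$$

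Now write
$$V_{j+1}^\Lambda-V_{j+1}^{(a)}=\big(\mathcal T_j^\Lambda V_j^\Lambda-\mathcal T_j^\Lambda\tilde V\big)+\big(\mathcal T_j^\Lambda\tilde V-\mathcal T_j^{(a)}V_j^{(a)}\big).$$
Apply (5.4) to the first bracket, using $\varphi_a\le d$, and (5.3) to the second. With Lemma 5.2, this gives
$$\Delta_{j+1}\le(CM^{-\delta_0}+C_M\epsilon)\Delta_j+C_M\epsilon^3R_j^{-1/2}.$$
For large $M$, and then small $\epsilon$, the induction closes. ∎

### 5.4. Proof of Theorem 2.3

From now on $M$ and $\epsilon$ are fixed. Put $U_0=\epsilon^6$, $\delta=\delta_0/4$ and $R_{-1}=1$. Let $Q$ be an $R_j$-block and $|\vartheta|\le1_Q$.

Apply Lemma 4.1(d) to $\mathcal D_\Lambda$ and $\mathcal D^{(a)}$, for both values of $a$. By Lemmas 5.1–5.3,
$$|E_j^\Lambda(\vartheta)-E_j^\emptyset(\vartheta)|\le CR_j^{-2\delta}e^{-c\sup_Qd/R_j}.\tag{5.5}$$

For two sets $\Lambda\ne\Lambda'$, let $\varphi$ be the distance to $\{0\}\times(\Lambda\triangle\Lambda')$. Iterating (5.3) and using Lemma 4.1(d) gives
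$$|E_j^\Lambda(\vartheta)-E_j^{\Lambda'}(\vartheta)|\le C^{j+2}e^{-c\sup_Q\varphi/R_j}.$$
By (5.5), the left-hand side is also at most $CR_j^{-2\delta}$. A geometric mean with a small fixed weight on the first bound yields
$$|E_j^\Lambda(\vartheta)-E_j^{\Lambda'}(\vartheta)|\le CR_j^{-\delta}e^{-c\sup_Q\varphi/R_j}.\tag{5.6}$$

Let $\vartheta_x$ be the indicator function of $(\mathbb R/\beta\mathbb Z)\times\{x\}$, and define
$$s_{\beta,N}(\Lambda,x)=\frac1{n-1}\operatorname{Re}\sum_{j=-1}^J\big[E_j^\Lambda(\vartheta_x)-E_j^\emptyset(\vartheta_x)\big].$$
This function is covariant under translations. By Lemma 3.1 and (5.1), its sum over $x$ is a difference of two Rényi entropies of $\Lambda$. The first belongs to the Gibbs state of $H_U$ at inverse temperature $\beta$, and the second to that of $H_0$ at $v\beta$.

Suppose that $\Lambda$ and $\Lambda'$ agree on $B_{2\rho}(y)$. Then $\varphi(t,x)\ge\max\{|t|,\rho\}$ for $x\in B_\rho(y)$, where $|t|$ is the distance to $0$ on the circle. Apply (5.6) to $\vartheta=\sum_{x\in B_\rho(y)}\pm\vartheta_x$, split into blocks. A suitable choice of signs gives
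$$\sum_{x\in B_\rho(y)}|s_{\beta,N}(\Lambda,x)-s_{\beta,N}(\Lambda',x)|\le C\sum_jR_j^{-\delta}(1+\rho/R_j)^2e^{-c\rho/R_j}\le C\rho^{-\delta}.\tag{5.7}$$
If $\Lambda$ contains all sites of $B_{2\rho}(y)$ and $\beta\ge4\rho$, then $d(t,x)\ge\frac12\max\{|t|,\rho\}$ for $x\in B_\rho(y)$. In this case (5.5) gives the same bound for $\sum_{x\in B_\rho(y)}|s_{\beta,N}(\Lambda,x)|$.

A finite $K$-regular subset of $\mathbb H$ is $CK$-regular in $\mathbb T_N$ for large $N$, so we use the above with $CK$ in place of $K$. By (5.7) with $\Lambda'=\emptyset$, applied to dyadic annuli, the functions $s_{\beta,N}(\Lambda,\cdot)$ are uniformly summable.

Along the sequence defining the ground state, pass to a subsequence on which $s_{\beta,N}(\Lambda,x)$ converges for each of the countably many pairs $(\Lambda,x)$. The two Gibbs entropies converge to $S_n^U(\Lambda)$ and $S_n^0(\Lambda)$. The limit $s$ has all three properties. ∎

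## 6. The logarithmic term

We identify a subset of the plane with the set of sites it contains. Constants may now depend on the polygon.

### 6.1. Reduction to the vertices

Let $s$ be a density, defined for the polygons $L\mathsf P$ and for wedges and half-planes. Assume that it has properties 2 and 3 of Theorem 2.3 with some $\delta\ge0$. If $\delta=0$, assume also that $s(\Lambda,\cdot)$ vanishes outside $\Lambda$.

For the $i$th vertex $y_i$, let $W_i$ be the tangent wedge of $\mathsf P$, translated to have apex $0$. With $t_l$ and $H_l$ as in (2.2), put
$$s_i(x)=s(W_i,x)-\sum_{l=1}^21_{\{x\cdot t_l>0\}}s(H_l,x).$$
For the edge which starts at $y_i$, in a fixed orientation of $\partial\mathsf P$, we use $\ge$ instead of $>$.

**Lemma 6.1.** *We have $\sum_{\rho\le|x|<2\rho}|s_i(x)|\le C\rho^{-\delta}$ for $\rho\ge1$. There are $A\in\mathbb R$ and $\sigma>0$ such that*
$$\sum_xs(\Lambda_L,x)=AL+\sum_{i=1}^m\sum_{|x|<\sigma L}s_i(x)+O(L^{-\delta}).$$

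*Proof.* For an edge $e$ of $\mathsf P$, let $H_e$ be the closed half-plane which agrees with $\mathsf P$ near the midpoint of $e$. Let $Z_e$ be the strip of points whose orthogonal projection to $\partial H_e$ lies in $e$, with the end point of $e$ excluded.

The function $s(H_e,\cdot)$ is periodic along $e$. By (2.5), the part of $Z_e$ at distance between $\rho$ and $2\rho$ from $e$ therefore contributes at most $C\rho^{-1-\delta}$ to $\sum|s(H_e,x)|$. Thus $A_e=\sum_{x\in Z_e}s(H_e,x)$ converges absolutely, and
$$\sum_{x\in LZ_e}s(LH_e,x)=LA_e .$$
Put $A=\sum_eA_e$. It remains to sum
$$r_L(x)=s(L\mathsf P,x)-\sum_e1_{LZ_e}(x)s(LH_e,x).$$
The region $|x|\ge CL$ contributes $O(L^{-\delta})$, by the preceding estimate and (2.5).

A point of $\overline{Z_e}$ lies on $\partial H_e$ only if it lies on $e$. Every point which is not a vertex therefore has a neighbourhood on whose dilate $r_L$ is a combination of differences covered by (2.5). Near an edge $e$ we pair $s(L\mathsf P,\cdot)$ with $s(LH_e,\cdot)$. Every other non-zero term is compared with $\emptyset$ or $\mathbb H$. By compactness, the complement of the discs $B_{\sigma L}(Ly_i)$ contributes $O(L^{-\delta})$.

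For small $\sigma$, the same comparisons and property 2 give
$$\sum_{|x|<\sigma L}|r_L(Ly_i+x)-s_i(x)|\le CL^{-\delta}.$$
The first claim follows from the same covering argument, applied to the annulus $1\le|y|\le2$. ∎

### 6.2. The continuum limit of the free density

Put $s^0(\Lambda,x)=2\eta_n(1_\Lambda P1_\Lambda)(x,x)$. The localisation in the next lemma adapts the Hilbert–Schmidt argument of [2, Section 3.3].

**Lemma 6.2.** *(a) Let $\Lambda,\Lambda'$ agree on $B_{2\rho}(y)$, with $\rho\ge1$, and let $\Omega\subset B_\rho(y)$. Then*
$$\big\|1_\Omega\big[\eta_n(1_\Lambda P1_\Lambda)-\eta_n(1_{\Lambda'}P1_{\Lambda'})\big]1_\Omega\big\|_1\le C.$$
*The same holds in the continuum for $P_D$ and all $\rho>0$.*

*(b) Let each of $W,W'$ be a wedge, a half-plane, $\emptyset$ or $\mathbb R^2$, and suppose they agree on $B_{2r}(y)$. Let $\Omega\subset B_r(y)$ be bounded by finitely many segments and circular arcs. Then there is $\delta'>0$ such that, as $\rho\to\infty$,*
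$$\sum_{x\in\rho\Omega}\big[s^0(\rho W,x)-s^0(\rho W',x)\big]=4\int_\Omega\big[\varrho_n(W,\cdot)-\varrho_n(W',\cdot)\big]+O(\rho^{-\delta'}).$$

*Proof.* We have $t^n+(1-t)^n=\prod_k|1-t+te^{i\lambda_k}|$ on $[0,1]$. Hence
$$\eta_n(t)=\sum_{l\ge1}c_l\big(4t(1-t)\big)^l,\qquad c_l=\frac{\sum_k\sin^{2l}(\lambda_k/2)}{2(n-1)l}\le Ce^{-cl}.$$
With the unitary operator $\Sigma=1-2P$, this becomes
$$\eta_n(1_\Lambda P1_\Lambda)=\sum_{l\ge1}c_lY_l(\Lambda),\qquad Y_l(\Lambda)=(1_\Lambda\Sigma1_{\Lambda^c}\Sigma)^l1_\Lambda .$$

We use a unit cell for the index-three sublattice $\mathbb L'=\{y\in\mathbb L:\xi_F\cdot y\in2\pi\mathbb Z\}$. Then $\Sigma$ has a periodic $6\times6$ symbol $\hat\Sigma(\xi)$, which is singular only at $\xi=0$. By (2.1), near $0$ it equals a symbol $\hat\Sigma_\infty$, homogeneous of degree zero, plus a remainder whose derivatives of order $k$ are $O(|\xi|^{1-k})$.

Up to a constant unitary, the multiplier $\Sigma_\infty$ is the direct sum of two copies of $1-2P_D$ and a constant matrix. A dyadic decomposition in $\xi$ shows that the kernel of $\Sigma$ is $O(|x|^{-2})$. It agrees with that of $\Sigma_\infty$, multiplied by the area of the cell, up to $O(|x|^{-3})$.

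(a) Telescope $1_\Omega[Y_l(\Lambda)-Y_l(\Lambda')]1_\Omega$. Each term contains the factor $1_\Lambda-1_{\Lambda'}$, which is supported outside $B_{2\rho}(y)$.

Let $B^i$ be the disc about $y$ of radius $\rho(1+i/(2l))$. Starting from the left, insert $1=1_{B^i}+1_{(B^i)^c}$ after the $i$th factor $\Sigma$, and stop at the first complement. Do the same from the right. We obtain at most $Cl^3$ products of contractions. Each contains a factor $1_{B^{i-1}}\Sigma1_{(B^i)^c}$ and the adjoint of another such factor. These factors have Hilbert–Schmidt norm at most $Cl$. Thus the trace norm is at most $Cl^5$, which is summable against $c_l$. The continuum proof is identical.

(b) Embed $\ell^2(\mathbb H)$ isometrically into $L^2(\mathbb R^2;\mathbb C^6)$, as the functions which are constant on the cells of $\rho^{-1}\mathbb L'$. Let $\Pi^\rho$ be the projection onto the image, so that $\|1-\Pi^\rho\|_{H^{1/4}\to L^2}\le C\rho^{-1/4}$.

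The operator $\Sigma$ becomes the multiplier $\hat\Sigma(\xi/\rho)$ times $\Pi^\rho$. It therefore differs from $\Sigma_\infty$ by $O(\rho^{-1/4})$ as a map from $H^{1/4}$ to $L^2$. The same rate holds for the indicator functions in (a), since their lattice and continuum versions differ only within distance $C/\rho$ of the boundary. All continuum factors are bounded on $H^{1/4}$. Here we use the standard multiplier and Hardy inequalities in $H^s$, $s<\frac12$, for piecewise smooth boundaries.

By the kernel asymptotics, the two distinguished factors converge in Hilbert–Schmidt norm with error $C^l\rho^{-1/4}$. Their limits are Hilbert–Schmidt from $L^2$ to $H^{1/4}$, with norm at most $C^l$, because the kernel of $\Sigma_\infty$ is smooth off the diagonal.

By cyclicity, each trace in (a) has the form $\operatorname{tr}(O_1X_1O_2X_2)$, where $X_1,X_2$ are the distinguished factors and $O_1,O_2$ are products of contractions. Telescope each $O_iX_i$ with the continuum factors on the right. The lattice and continuum traces then differ by at most $C^l\rho^{-1/4}$.

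After summing the $Cl^3$ products, the error for $Y_l$ is at most $\min\{C^l\rho^{-1/4},Cl^5\}$. Its sum against $c_l$ is $O(\rho^{-\delta'})$. The constant block of $\Sigma_\infty$ commutes with indicator functions and contributes nothing. The two Dirac blocks and the two spins give the factor $4$. ∎

Part (a), with $\Lambda'=\emptyset$ or $\Lambda'=\mathbb R^2$, shows that the densities $\varrho_n$ exist. Together with the covering argument of Lemma 6.1, it shows that (2.2) converges absolutely. By Euclidean covariance, (2.2) depends only on $\theta$.

### 6.3. Proof of Theorem 2.1

Choose $K=Cm$ so large that all sets $\Lambda_L$ are $K$-regular, as well as all intersections of a wedge or half-plane with a disc. Let $s$ be the density of Theorem 2.3.

For a wedge or half-plane $W$, put $s(W,x)=\lim_{\rho\to\infty}s(W\cap B_\rho(0),x)$. The limit exists by (2.5), and properties 2 and 3 persist. We may thus apply Lemma 6.1 with $\delta>0$. The functions $s_i$ are summable, with tails $O(L^{-\delta})$ outside $B_{\sigma L}(0)$. This proves (2.4).

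By Lemma 6.2(a), the free density $s^0$ satisfies the hypotheses of Lemma 6.1 with $\delta=0$. Divide the annulus $1\le|y|<2$ into finitely many pieces on which $s_i^0$ is a combination of the differences in Lemma 6.2(b). This gives
$$\sum_{\rho\le|x|<2\rho}s_i^0(x)=-4a_n(\theta_i)\log2+O(\rho^{-\delta'}).$$
Summing over dyadic $\rho\le\sigma L$, we obtain
$$S_n^0(\Lambda_L)=A_0L-4\log L\sum_{i=1}^ma_n(\theta_i)+O(1).$$
Adding (2.4) proves (2.3), with $A=A_0+A'$. ∎
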